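\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{proposition}[thm]{PROPOSITION}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{definition}[thm]{DEFINITION}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Rr}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Decoherence by GKS--Lindblad generators in two dimensions.\\
No self-correcting quantum memory with commuting interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A two-dimensional spin system in a heat bath can keep a classical bit for a very long time. It is shown that it cannot keep a qubit, whatever its commuting finite-range interaction and whatever the positive temperature. The entanglement of any state with a reference system is bounded by its rate of entropy production, with a constant independent of the size. A qubit encoded in equilibrium is therefore lost in a bounded time. For $n$ spins the whole evolution is close to an entanglement breaking channel after a time of order $n$. A quasi-polynomial bound persists under weak noncommuting perturbations.
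\\[3ex]
PACS numbers: \quad 03.65.Yz, \quad 03.67.Pp, \quad 05.50.+q
\\[1ex]
Keywords: open system, Lindblad generator, decoherence, quantum memory
\end{abstract}

\section{Introduction}

The Markovian evolution of a finite open system has a generator of the form found in \cite{GKS76,L76}, a commutator plus a sum of simple generators. For a single simple generator, Baumgartner, Narnhofer and Thirring \cite{BNT} determined all stationary states. In particular they found out which phase relations escape dephasing. In a heat bath at positive temperature none escapes forever. But a large system may have long-lived states, and one wants to know whether phase relations between them can be long-lived too.

This is the problem of the self-correcting quantum memory, reviewed in \cite{B16}. For a classical bit two dimensions suffice, as the Ising model shows. For a qubit there is the toric code in four dimensions \cite{DKLP02,AHHH10}, and a construction in three dimensions has been announced \cite{BDL26}. Chains thermalize at every temperature \cite{BC25,CDL26}. In two dimensions a quantum memory has long been expected to be impossible.

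The evidence is of three kinds. First, particular models thermalize completely. A uniform spectral gap is known for the toric code \cite{AFH09} and for Abelian and non-Abelian quantum doubles \cite{KLT16,LPP23}, and a logarithmic Sobolev inequality for the Abelian ones \cite{S26}. No such statement can hold for all models, because of classical order. Second, energy barriers are bounded in stabilizer codes \cite{BT09} and in commuting projector codes with local topological order \cite{LP13}. This alone does not bound a lifetime, and protection by entropic barriers has been proposed \cite{BAP14}. Third, Hastings \cite{H11} showed that Gibbs states of commuting Hamiltonians in the plane have no topological order. That is a statement on the structure of the equilibrium state. To our knowledge no bound on the lifetime has been available for the whole class of commuting interactions.

We prove such a bound. The system evolves with a generator
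\begin{equation}\label{gen}
\D(\rho)=-i[H',\rho]+\sum_h\D_h(\rho),\qquad
\D_h(\rho)=h\rho h^\dag-\tfrac12(h^\dag h\rho+\rho h^\dag h),
\end{equation}
which leaves the Gibbs state stationary and couples every spin to the bath with a rate $g$. The Davies generator is the standard example. We construct a channel $\M$ which performs a measurement and then prepares a new state from the classical result. Every state $\rho$ of the system together with a reference system obeys
\[
\|\rho-\M\rho\|_1^2\;\le\;\frac Kg\times\big(\text{entropy production in }\rho\big),
\]
where $K$ depends only on the temperature and on the strength and range of the interaction. So a state which changes slowly holds only classical information.

This is Theorem \ref{main}. It needs no translation invariance, no stabilizer or anyon structure, no decay of correlations and no detailed balance. Encoding and decoding are arbitrary. In dimension $d\ge3$ the same proof bounds the lifetime by $\exp O(L^{d-2})$, where $L$ is the linear size. Theorem \ref{perturb} treats weak noncommuting perturbations in the plane. Strongly noncommuting interactions are not covered.

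The proof has four steps. A state with small entropy production is represented by an operator which almost commutes with every single spin. An operator which is trivial on every strip is classical, by the decomposition of Bravyi and Vyalyi \cite{BV05}. Passing from single spins to a strip costs only a power of its length. Finally, thermal fluctuations cut the strips into pieces of bounded mean length. The combination of random holes with the decomposition of \cite{BV05} is due to Hastings \cite{H11}, whose work is the closest to ours. Small entropy production as a criterion for metastable states has been used in \cite{BCV25}.

\section{Thermal generators}

\subsection{Basic properties}

The lattice is the torus $(\mathbb Z/L\mathbb Z)^d$, $d\ge2$, with the maximum distance. It has $n=L^d$ sites, each carrying $\mathbb C^q$, and $\Hh$ is the tensor product. The Hamiltonian is $H=\sum_xH_x$. Each $H_x$ is selfadjoint with $\|H_x\|\le J$, and acts on a set $B_x\ni x$ of diameter at most $r$. We assume $r\ge1$ and $L\ge6r$. The terms may differ from site to site, so open boundaries and defects are included. We call $H$ \emph{commuting} if all $H_x$ commute with each other. The Gibbs state is $\sigma=e^{-\beta H}/\Tr e^{-\beta H}$, with $\beta<\infty$.

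We put $m=(2r+1)^d$. At most $m$ terms act on a given site. The letter $c$ denotes constants which depend only on $r$ and $d$.

A finite dimensional reference space $\Rr$ is always present, and the evolution does not act on it. States $\rho$ and operators $X$ live on $\Rr\otimes\Hh$. Operators and maps defined on $\Hh$ are extended by the identity; in particular $\sigma$ stands for $\one\otimes\sigma$. For a positive operator $w$ we write
\[
\|X\|_w^2=\Tr[XwX^\dag].
\]
This expression is linear in $w$. The map $\tau_x$ takes the normalized partial trace over the site $x$ and puts the unit matrix there.

A direct calculation with (\ref{gen}) gives, in the Heisenberg picture,
\begin{equation}\label{gamma}
\D^\dag(X^\dag X)=\D^\dag(X^\dag)X+X^\dag\D^\dag(X)+\sum_h[h,X]^\dag[h,X].
\end{equation}
If $\D(\sigma)=0$, the initial rate of decrease of $\|X\|_\sigma^2$ is therefore
\[
\E(X)=\sum_h\|[h,X]\|_\sigma^2 .
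\]

\begin{definition}\label{thermal}{\bf Thermal generators:}
The generator $\D$ is thermal with rate $g>0$ if $\D(\sigma)=0$ and, for all $X$,
\begin{equation}\label{rate}
\E(X)\ge g\sum_x\|X-\tau_xX\|_\sigma^2 .
\end{equation}
Its semigroup is denoted by $\TT^t=e^{t\D}$.
\end{definition}

Both sides of (\ref{rate}) are sums over the matrix elements with respect to $\Rr$, so the condition does not depend on $\Rr$. A thermal generator stays thermal, with the same rate, if one adds any generator which annihilates $\sigma$. The added part may be nonlocal and arbitrarily strong.

Let $S_{x,\mu}$, $\mu=1,\dots,q^2$, be selfadjoint matrices at the site $x$, orthonormal with respect to the normalized trace. Let $S_{x,\mu}=\sum_\nu S_{x,\mu}(\nu)$ be their decomposition into Bohr frequencies of $H$. The Davies generator \cite{D74} has the operators $h=\sqrt{\gamma(\nu)}\,S_{x,\mu}(\nu)$. Its rates $\gamma(\nu)>0$ satisfy the KMS condition, so that $\D(\sigma)=0$.

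\begin{proposition}\label{davies}{\bf The Davies generator is thermal.}
For commuting $H$ one may take $g=q^{2-2m}\min_{|\nu|\le2mJ}\gamma(\nu)$.
\end{proposition}
\begin{proof}
We have $\tau_xX=q^{-2}\sum_\mu S_{x,\mu}XS_{x,\mu}$ and $q^{-2}\sum_\mu S_{x,\mu}^2=\one$. Hence $X-\tau_xX=q^{-2}\sum_\mu S_{x,\mu}[S_{x,\mu},X]$, and
\begin{equation}\label{twirl}
\|X-\tau_xX\|_\sigma^2\le q^{-2}\sum_\mu\|[S_{x,\mu},X]\|_\sigma^2 .
\end{equation}
Only the terms of $H$ acting on $x$ move $S_{x,\mu}$. Together they act on at most $m$ sites. So at most $q^{2m}$ frequencies occur, all with $|\nu|\le2mJ$. Now apply the Cauchy--Schwarz inequality to the sum over $\nu$.
\end{proof}

For noncommuting $H$, (\ref{rate}) has to be checked for the model at hand. By (\ref{twirl}) it holds, with $g=q^2$, for the generator built from the operators $S_{x,\mu}$ and $\sigma^{1/2}S_{x,\mu}\sigma^{-1/2}$. A suitable $H'$ makes $\sigma$ stationary for this generator, see \cite{DLL24}.

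\subsection{Entropy production}

Write $D(\rho\|\rho')=\Tr\rho(\log\rho-\log\rho')$ and
\[
F(\rho)=D(\rho\,\|\,\rho_\Rr\otimes\sigma),
\]
where $\rho_\Rr$ is the restriction to $\Rr$. The conditional entropy of the system is at least $-n\log q$, and $\|\log\sigma\|\le n\log q+2\beta Jn$. Therefore
\begin{equation}\label{budget}
0\le F(\rho)\le2n(\log q+\beta J).
\end{equation}
For $\rho$ of full rank the entropy production \cite{S78} is
\[
\Pp(\rho)=-\frac d{dt}F(\TT^t\rho)\Big|_{t=0}.
\]
Full rank is preserved in time, by the differential inequality for eigenvalues in \cite{BNT}.

The next lemma turns a state into an operator. Its proof uses the variational description of relative entropy \cite{K86}. Related comparisons of entropy production with quadratic forms are studied in \cite{KT13,W26}.

\begin{lem}\label{entropy}{\bf Slow states come from slow operators.}
Let $\D(\sigma)=0$ and let $\rho$ have full rank. There is an operator $X$ with
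\[
\rho=X\sigma X^\dag,\qquad \E(X)\le\Pp(\rho).
\]
\end{lem}
\begin{proof}
Let $\rho=\sum_jp_jE_j$ and $\sigma=\sum_ls_lF_l$ be the spectral decompositions. For $u>0$ define
\[
f_u=\max_Y\big\{2\operatorname{Re}\Tr[\rho Y]-u\Tr[\rho Y^\dag Y]-\Tr[\sigma YY^\dag]\big\}.
\]
The maximizer solves $\sigma Y+uY\rho=\rho$. Thus
\[
Y_u^\dag=\sum_{j,l}\frac{p_j}{s_l+up_j}E_jF_l,\qquad
f_u=\sum_{j,l}\frac{p_j^2\,\Tr[E_jF_l]}{s_l+up_j}.
\]
Integration gives $\Tr\rho(\log\rho-\log\sigma)=\int_0^\infty\big(f_u-(1+u)^{-1}\big)du$. This differs from $F(\rho)$ by the entropy of $\rho_\Rr$, which is constant in time.

In the time derivative of $f_u$ the maximizer $Y=Y_u$ may be kept fixed. Since $\Tr[\sigma\D^\dag(YY^\dag)]=0$, we can write
\[
\dot f_u=\Tr[\rho\,\D^\dag(Y+Y^\dag-uY^\dag Y)]-\Tr[\sigma\D^\dag(YY^\dag)].
\]
Insert (\ref{gamma}). The terms containing $\D^\dag(Y)$ add up to
$\Tr[\D^\dag(Y)(\rho-u\rho Y^\dag-Y^\dag\sigma)]=0$, and those containing $\D^\dag(Y^\dag)$ to its complex conjugate. What remains is
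\[
-\dot f_u=u\sum_h\|[h,Y_u]\|_\rho^2+\E(Y_u^\dag).
\]
This is bounded near $u=0$ and $O(u^{-2})$ at infinity, locally uniformly in $\rho$. We may thus differentiate under the integral, and $\Pp(\rho)\ge\int_0^\infty\E(Y_u^\dag)\,du$.

For $a>0$ and real $\theta$ one has $\int_0^\infty u^{-1/2+i\theta}(u+a)^{-1}du=\pi a^{-1/2+i\theta}/\cosh\pi\theta$. So the Mellin transform of $Y_u^\dag$ is $\pi X_\theta/\cosh\pi\theta$, with
\[
X_\theta=\rho^{1/2-i\theta}\sigma^{-1/2+i\theta}.
\]
Plancherel's theorem for the Mellin transform gives
\[
\Pp(\rho)\ge\int_{-\infty}^\infty\E(X_\theta)\,\frac{\pi\,d\theta}{2\cosh^2\pi\theta}.
\]
The measure on the right has total mass one. Hence $\E(X_\theta)\le\Pp(\rho)$ for some $\theta$. Every $X_\theta$ satisfies $X_\theta\sigma X_\theta^\dag=\rho$.
\end{proof}

\section{Commuting interactions}

We shall write $\sigma$ as a sum of operators of the following kind.

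\begin{definition}\label{weight}{\bf Local weights:}
A local weight of range $r$ is a product $w$ of mutually commuting positive definite operators on $\Hh$, its factors, each acting on a set of diameter at most $r$. The condition number of a factor is the ratio of its largest to its smallest eigenvalue. For a set $M$ of sites, $\kappa(M)$ is the product of the condition numbers of the factors which touch $M$. The weight has size $k\ge2$ if $\kappa(M)\le k$ for every cube $M$ of side at most $4r$.
\end{definition}

Let $W_A$ be the algebra of operators on $\Rr\otimes\Hh$ which act trivially on all sites of $A$. For a given operator $X$ put
\[
\delta_w(A)=\min_{Y\in W_A}\|X-Y\|_w,\qquad e_w(x)=\|X-\tau_xX\|_w .
\]

\subsection{Splitting along layers}

Divide the torus, along the first coordinate, into cyclically ordered layers $T_i$ of thickness between $r$ and $2r$. There are at least three of them. The \emph{slabs} are the sets $S_i=T_i\cup T_{i+1}$. For $d=2$ they are strips. Every site lies in two slabs, and every factor of a local weight acts inside some slab.

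\begin{lem}\label{layers}{\bf Operators trivial on all slabs are classical.}
For a local weight $w$ there are mutually orthogonal projectors $P_\alpha$ on $\Hh$ which commute with $w$, sum to $\one$, and have the following property. Put
\begin{equation}\label{classical}
\hat w_\alpha=\frac{P_\alpha w}{\Tr_\Hh[P_\alpha w]},\qquad
X_w=\sum_\alpha\Tr_\Hh[\hat w_\alpha X]\otimes P_\alpha .
\end{equation}
Then, for every $X$, one has $\|X_w\|_w\le\|X\|_w$ and
\[
\|X-X_w\|_w^2\le\sum_i\delta_w(S_i)^2 .
\]
\end{lem}
\begin{proof}
The decomposition is that of \cite{BV05}. Assign each factor to one slab containing it. Expand a factor assigned to $S_{i-1}$ as $\sum_aG'_a\otimes G_a$, with linearly independent $G_a'$ on $T_{i-1}$ and with $G_a$ on $T_i$. Let $\mathcal A_i$ be the unital $*$-algebra generated by all these $G_a$.

A factor assigned to $S_i$ commutes with those assigned to $S_{i-1}$, and the two slabs overlap only in $T_i$. By linear independence it commutes with $\mathcal A_i$. It therefore belongs to
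\[
\mathcal B_i=\mathcal A_i'\otimes\mathcal A_{i+1},
\]
where the commutant $\mathcal A_i'$ is taken on the space of $T_i$.

That space splits as $\bigoplus_{\alpha_i}\Hh^-_{\alpha_i}\otimes\Hh^+_{\alpha_i}$. The algebra $\mathcal A_i$ consists of all block diagonal operators acting on the first factors, and $\mathcal A_i'$ of those acting on the second. With $\alpha=(\alpha_i)_i$ we get
\[
\Hh=\bigoplus_\alpha\bigotimes_i\big(\Hh^+_{\alpha_i}\otimes\Hh^-_{\alpha_{i+1}}\big),\qquad
w=\bigoplus_\alpha\bigotimes_iw_i^{\alpha_i\alpha_{i+1}}.
\]
Let $P_\alpha$ project onto the summands.

Define a map $\mathbb E_i$ in two steps. First delete the blocks of $X$ which are off-diagonal in $\alpha_i$ or in $\alpha_{i+1}$. Then take, in each remaining block, the partial expectation over $\Hh^+_{\alpha_i}\otimes\Hh^-_{\alpha_{i+1}}$ in the normalized state $w_i^{\alpha_i\alpha_{i+1}}$. This map projects onto the commutant of $\mathcal B_i$ in $\Rr\otimes\Hh$. By the form of $w$, we have $\Tr[wY^\dag X]=\Tr[wY^\dag\mathbb E_iX]$ for $Y$ in this commutant. So $\mathbb E_i$ is an orthogonal projection for $\|\cdot\|_w$.

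The partial expectations concern different tensor factors. Hence the $\mathbb E_i$ commute, and their product is the map $X\mapsto X_w$. For commuting orthogonal projections $1-\prod_i\mathbb E_i\le\sum_i(1-\mathbb E_i)$. Finally, $\mathcal B_i$ acts on $S_i$, so the range of $\mathbb E_i$ contains $W_{S_i}$. This gives $\|X-\mathbb E_iX\|_w\le\delta_w(S_i)$.
\end{proof}

\subsection{From single sites to slabs}

The algebras $\mathcal B_i$ extend along the whole slab and may have a complicated nonlocal structure. Working with $W_A$ avoids any analysis of them. Two rules suffice. The second is a change of measure in the manner of \cite{HS87}.

\begin{lem}\label{rules}{\bf Separating and gluing.}
Let $w$ be a local weight of range $r$.
\begin{description}
\item[a)] If $\operatorname{dist}(A,B)>2r$, then $\delta_w(A\cup B)^2\le\delta_w(A)^2+\delta_w(B)^2$.
\item[b)] For all sets $A$ and $M$,
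\[
\delta_w(A\cup M)^2\le\kappa(M)\Big(\delta_w(A)^2+\sum_{x\in M}e_w(x)^2\Big).
\]
\end{description}
\end{lem}
\begin{proof}
a) Write $w=w_Aw'$, where $w_A$ collects the factors touching $A$, so that $w'\in W_A$. The orthogonal projection onto $W_A$ is
\[
\Pi_AX=\Tr_A[Xw_A]\,(\Tr_Aw_A)^{-1}.
\]
Indeed $\Pi_AX\in W_A$ and $\Tr_A[(X-\Pi_AX)w]=0$. The map $\Pi_A$ acts only on the sites within distance $r$ of $A$. Hence $\Pi_A$ and $\Pi_B$ commute. Their product projects onto $W_A\cap W_B=W_{A\cup B}$, and a) follows.

b) Now write $w=w_Mw'$ with $w'\in W_M$. For the norm $\|\cdot\|_{w'}$ the $\tau_x$, $x\in M$, are commuting orthogonal projections. Let $\tau_M$ be their product. The operator $\tau_M\Pi_AX$ belongs to $W_{A\cup M}$, and
\begin{align*}
\|X-\tau_M\Pi_AX\|_{w'}^2&=\|X-\tau_MX\|_{w'}^2+\|\tau_M(X-\Pi_AX)\|_{w'}^2\\
&\le\sum_{x\in M}\|X-\tau_xX\|_{w'}^2+\|X-\Pi_AX\|_{w'}^2 .
\end{align*}
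There is a number $a>0$ with $aw'\le w\le a\kappa(M)w'$. Returning to the norm $\|\cdot\|_w$ on both sides gives b).
\end{proof}

\begin{lem}\label{boxes}{\bf Pieces of a slab.}
Let $w$ have range $r$ and size $k$. Let $A$ be a box of thickness at most $4r$ in the first direction and with sides at most $\ell$ in the others. It may close around the torus. Then
\[
\delta_w(A)^2\le K(\ell)\sum_{x\in A}e_w(x)^2,\qquad
K(\ell)=\begin{cases}k^{2+\log_2\ell},&d=2,\\ k^{c\ell^{d-2}},&d\ge3.\end{cases}
\]
\end{lem}
\begin{proof}
Let $d=2$. If $A$ closes around the torus, or its ends are within distance $2r$ around the torus, first remove a block of length $2r$. By Lemma \ref{rules}b) this costs a factor $k$.

A piece of length at most $4r$ has the constant $k$, by b) applied with the empty set. From a longer piece remove a block of length $2r$ in the middle. This costs a factor $k$ and leaves two pieces of at most half the length, at distance greater than $2r$. By a), their union has the larger of their two constants. After at most $\log_2\ell$ halvings the procedure ends.

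For $d\ge3$ do the same in all $d-1$ long directions at once. The walls removed from a box with sides $\ell$ are covered by $c\ell^{d-2}$ cubes of side $4r$. The exponents form a geometric series, with sum at most $c\ell^{d-2}$ for a new $c$.
\end{proof}

\subsection{Thermal holes}

For $d=2$ the two previous subsections already give a bound polynomial in $L$. The dependence on $L$ is removed by a random cluster representation \cite{ES88,H11}.

Let $H$ be commuting. Split each Boltzmann factor as
\[
e^{-\beta H_x}=w_x^0+w_x^1,\qquad w_x^0=\tfrac12e^{-\beta J}\one .
\]
Both parts are positive definite, with condition numbers at most $\kappa_0=2e^{2\beta J}$. Expanding the product gives
\[
\sigma=\sum_{\omega\in\{0,1\}^n}w_\omega,\qquad
w_\omega=\prod_xw_x^{\omega_x}\Big/\Tr e^{-\beta H}.
\]
The $w_\omega$ and $\sigma$ are local weights of range $r$ and size $k=\kappa_0^{(6r)^d}$. We abbreviate $X_{w_\omega}$, defined in (\ref{classical}), as $X_\omega$.

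\begin{proposition}\label{holes}{\bf Slow operators are almost classical.}
For all $X$,
\[
\sum_\omega\|X-X_\omega\|_{w_\omega}^2\le K_0\sum_x\|X-\tau_xX\|_\sigma^2 .
\]
Here $K_0=\exp\big(c(1+\beta J)^2\big)$ if $d=2$, and $K_0=\exp\big(c(1+\beta J)L^{d-2}\big)$ if $d\ge3$.
\end{proposition}
\begin{proof}
For $d\ge3$, apply Lemmas \ref{layers} and \ref{boxes} to each $w_\omega$ and sum over $\omega$.

Let $d=2$ and fix a strip $S$. Divide it into consecutive blocks of length between $2r$ and $4r$. For given $\omega$ call a block a \emph{hole} if $\omega_x=0$ for all terms touching it. A \emph{run} is a maximal sequence of consecutive blocks which are not holes.

The union $M$ of the holes has $\kappa(M)=1$, and different runs are at distance greater than $2r$. Lemmas \ref{rules} and \ref{boxes} give
\begin{equation}\label{runs}
\delta_{w_\omega}(S)^2\le\sum_{x\in S}f_x(\omega)\,\|X-\tau_xX\|_{w_\omega}^2 .
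\end{equation}
Here $f_x=1$ if $x$ lies in a hole, and $f_x=K(4rj)$ if $x$ lies in a run of $j$ blocks.

On a joint eigenvector of the $H_x$, the eigenvalues of $w_\omega\sigma^{-1}$ form a probability distribution for $\omega$. Under it the $\omega_x$ are independent, and each is zero with probability at least $1/\kappa_0$. So each block is a hole with probability at least $1/k$. No term touches two non-adjacent blocks, so these events are independent for pairwise non-adjacent blocks.

A run of $j$ blocks containing $x$ has at most $j$ possible positions, and contains $\lfloor j/2\rfloor$ pairwise non-adjacent blocks. The expectation of $f_x$ is therefore at most
\[
K_1=1+\sum_{j\ge1}j\,(1-1/k)^{\lfloor j/2\rfloor}\,k^2(4rj)^{\log_2k}
\le\exp(c\log^2k).
\]
The last step follows by comparison with a Gamma integral. This bound holds on every joint eigenvector, which means
\[
\sum_\omega f_x(\omega)\,w_\omega\le K_1\sigma .
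\]
The operator $X-\tau_xX$ does not depend on $\omega$. Summing (\ref{runs}) over $\omega$ thus gives
\[
\sum_\omega\delta_{w_\omega}(S)^2\le K_1\sum_{x\in S}\|X-\tau_xX\|_\sigma^2 .
\]
Now sum over the strips and use Lemma \ref{layers}.
\end{proof}

\subsection{The paths of states}

The operators $N_\omega=(w_\omega\sigma^{-1})^{1/2}$ satisfy $\sum_\omega N_\omega^2=\one$. Let $P_{\omega,\alpha}$ and $\hat w_{\omega,\alpha}$ be the projectors and states which Lemma \ref{layers} attaches to $w_\omega$. Define
\[
\M(\rho)=\sum_\omega\M_\omega(N_\omega\rho N_\omega),\qquad
\M_\omega(\zeta)=\sum_\alpha\Tr_\Hh[P_{\omega,\alpha}\zeta]\otimes\hat w_{\omega,\alpha}.
\]
The channel $\M$ measures $(\omega,\alpha)$ and prepares $\hat w_{\omega,\alpha}$. It depends only on $H$ and $\beta$. It is \emph{entanglement breaking}: all its outputs are separable between $\Rr$ and $\Hh$.

\begin{thm}\label{main}{\bf Only classical information is long-lived.}
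Let $H$ be commuting and let $\D$ be thermal with rate $g$. Put
\[
K=\exp\big(c(1+\beta J)^2\big)\quad\text{if }d=2,\qquad
K=\exp\big(c(1+\beta J)L^{d-2}\big)\quad\text{if }d\ge3,
\]
with a suitable $c=c(r,d)$. The following holds for every reference space.
\begin{description}
\item[a) Entanglement requires dissipation.] For $\rho$ of full rank,
\[
\|\rho-\M\rho\|_1^2\le\frac Kg\,\Pp(\rho).
\]
\item[b) The evolution breaks entanglement.] The channel
$\mathcal C^t=\frac1t\int_0^t\TT^{t-s}\M\TT^s\,ds$
is entanglement breaking, and for every state $\rho$
\[
\|\TT^t\rho-\mathcal C^t\rho\|_1^2\le\frac{K\,F(\rho)}{g\,t}.
\]
In particular, in the diamond norm,
\[
\|\TT^t-\mathcal C^t\|_\diamond^2\le\frac{2K(\log q+\beta J)\,n}{g\,t}.
\]
\item[c) Slow observables commute.] For operators $X,Y$ on $\Hh$ of norm at most one,
\[
\|[X,Y]\|_\sigma\le\sqrt{K/g}\,\Big(\sqrt{\E(X)}+\sqrt{\E(Y)}\Big).
\]
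\end{description}
\end{thm}
\begin{proof}
a) Take $X$ from Lemma \ref{entropy}, and put $\xi=X\sigma^{1/2}$. By (\ref{rate}),
\[
Q:=\sum_x\|X-\tau_xX\|_\sigma^2\le\Pp(\rho)/g .
\]
Consider three families of operators, as vectors in the direct sum over $\omega$ of Hilbert--Schmidt spaces:
\[
A_\omega=Xw_\omega^{1/2}=\xi N_\omega,\qquad
A'_\omega=X_\omega w_\omega^{1/2},\qquad
A''_\omega=N_\omega\xi .
\]
All three vectors have norm at most one. They satisfy
\[
\sum_\omega A_\omega A_\omega^\dag=\rho,\qquad
\M_\omega(A'_\omega A_\omega'^\dag)=A'_\omega A_\omega'^\dag,\qquad
\sum_\omega\M_\omega(A''_\omega A_\omega''^\dag)=\M\rho .
\]
The middle identity holds because $A'_\omega A_\omega'^\dag$ is a sum of positive operators on $\Rr$ tensored with the $\hat w_{\omega,\alpha}$. For two vectors of norm at most one,
\begin{equation}\label{trace}
\sum_\omega\|A_\omega A_\omega^\dag-A'_\omega A_\omega'^\dag\|_1\le2\|A-A'\|_2 .
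\end{equation}
Since the $\M_\omega$ contract the trace norm, we obtain
\[
\|\rho-\M\rho\|_1\le2\|A-A'\|_2+2\|A'-A''\|_2\le4\|A-A'\|_2+2\|A-A''\|_2 .
\]
Proposition \ref{holes} says $\|A-A'\|_2^2\le K_0Q$.

It remains to estimate $A-A''$. We have $N_\omega=\prod_xN_x^{\omega_x}$, with $N_x^j=(w_x^je^{\beta H_x})^{1/2}$. Put $\Phi_x(\zeta)=\sum_{j=0,1}N_x^j\zeta N_x^j$. In a joint eigenbasis of the $H_x$, each $\Phi_x$ multiplies matrix elements by numbers in $[0,1]$. Hence
\[
\|A-A''\|_2^2=2\Big\langle\xi,\Big(1-\prod_x\Phi_x\Big)\xi\Big\rangle
\le2\sum_x\langle\xi,(1-\Phi_x)\xi\rangle .
\]
The map $\Phi_x$ fixes $Y\sigma^{1/2}$ for every $Y\in W_{B_x}$. So the term $x$ is at most $\delta_\sigma(B_x)^2$, and this is at most $k\sum_{y\in B_x}e_\sigma(y)^2$ by Lemma \ref{rules}b). Thus $\|A-A''\|_2^2\le2mkQ$. Part a) follows for any $K\ge\big(4\sqrt{K_0}+2\sqrt{2mk}\big)^2$.

b) Compositions with other channels, and mixtures, preserve the property of being entanglement breaking. Let $\rho$ have full rank and put $\rho_s=\TT^s\rho$. Then
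\[
\|\TT^t\rho-\mathcal C^t\rho\|_1^2\le\frac1t\int_0^t\|\rho_s-\M\rho_s\|_1^2\,ds
\le\frac K{gt}\int_0^t\Pp(\rho_s)\,ds\le\frac{K F(\rho)}{gt}.
\]
Continuity extends this to all $\rho$. The bound in diamond norm follows from (\ref{budget}).

c) Now $X_\omega$ and $Y_\omega$ are combinations of the $P_{\omega,\alpha}$ with coefficients of modulus at most one. They commute with each other and with $w_\omega$. Use
\[
(XY-X_\omega Y_\omega)w_\omega^{1/2}=X(Y-Y_\omega)w_\omega^{1/2}+(X-X_\omega)w_\omega^{1/2}Y_\omega ,
\]
and the same identity with $X$ and $Y$ exchanged. This gives
\[
\|[X,Y]\|_{w_\omega}\le2\|X-X_\omega\|_{w_\omega}+2\|Y-Y_\omega\|_{w_\omega}.
\]
Take the $\ell^2$ norm over $\omega$, and apply Proposition \ref{holes} and (\ref{rate}).
\end{proof}

\section{Special systems and examples}

\subsection{Storing a qubit}

Let $\Rr=\mathbb C^2$ be maximally entangled with a qubit. Encode this qubit into $\Hh$ by any channel, with resulting joint state $\rho$. After the time $t$ decode it by any channel. Let $f(t)$ be the overlap of the result with the original entangled state. Separable states have overlap at most $1/2$.

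The number $\Delta=D(\rho_\Hh\|\sigma)$ is $\beta$ times the excess free energy of the encoded system. Since $F(\rho)$ is $\Delta$ plus the mutual information, $F(\rho)\le\Delta+\log4$. Theorem \ref{main}b) gives:

\begin{cor}\label{qubit}{\bf Lifetime of a qubit.}
For commuting $H$ and a thermal generator,
\[
f(t)\le\frac12+\frac12\sqrt{\frac{K(\Delta+\log4)}{g\,t}}\;.
\]
For $d=2$ the lifetime is bounded independently of the size if $\Delta$ is bounded. It is $O(n)$ for every encoding.
\end{cor}

The first case includes the encoding into a virtual subsystem of the Gibbs state, where $\Delta=0$. The second includes ground states, and metastable states of exponentially small Gibbs weight.

In \cite{AHHH10,AFH09} a memory is described by two anticommuting selfadjoint unitaries $X,Y$, both of which decay slowly. For such a pair $\|[X,Y]\|_\sigma=2$. By part c) of the theorem,
\[
\max\{\E(X),\E(Y)\}\ge g/K .
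\]

Part a) does not ask how the state was produced, so it applies also under active control. Suppose that, at some moment, the qubit can be decoded with fidelity $f>1/2$. Then the bath produces entropy, as measured by $\Pp$, at a rate of at least $g(2f-1)^2/K$.

\subsection{Weak noncommuting perturbations}

Commutativity was needed only inside each local weight, and the norm $\|X\|_w^2$ is linear in $w$. So the method applies whenever $\sigma$ is essentially a sum of local weights. Let $H=H^0+\sum_xV_x$, where $H^0$ is commuting, with parameters $r$ and $J$. Each $V_x$ is an arbitrary selfadjoint operator on a set containing $x$ of diameter at most $r$.

\begin{thm}\label{perturb}{\bf Stability.}
Let $d=2$. There are positive constants $\lambda$, $C$, $L_0$, depending only on $r$ and $\beta J$, with the following property. Let $\beta\|V_x\|\le\lambda$ for all $x$, let $L\ge L_0$, and let $\D$ be thermal with rate $g$ for the Gibbs state of $H$. Then the trace norm distance of any $\TT^t\rho$ from the separable states is at most
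\[
\frac2n+\sqrt{\frac{\exp(C\log^3n)\,F(\rho)}{g\,t}}\;.
\]
\end{thm}
\begin{proof}
By continuity we may assume that $\rho$ has full rank. Choose $s\le t$ with $\Pp(\TT^s\rho)\le F(\rho)/t$. The distance from the separable states cannot increase in time, so it suffices to treat $\TT^s\rho$. Write $\TT^s\rho=X\sigma X^\dag$ as in Lemma \ref{entropy}.

By Lemma \ref{polymer} of the Appendix, $\sigma=\sum_\Gamma w_\Gamma+\sigma'$ with $0\le\sigma'\le\sigma/n$. The $w_\Gamma$ are local weights of range $r'=O(\log n)$ and size $k=\exp O(\log^2n)$. For large $L$ we have $L\ge6r'$. Apply Lemmas \ref{layers} and \ref{boxes} with the range $r'$, and then (\ref{rate}):
\[
\eps^2:=\sum_\Gamma\|X-X_{w_\Gamma}\|_{w_\Gamma}^2\le2k^{2+\log_2L}\,\frac{F(\rho)}{gt}.
\]
The operator $\sum_\Gamma X_{w_\Gamma}w_\Gamma X_{w_\Gamma}^\dag$ is separable and has trace at most one. By (\ref{trace}), its distance from $\TT^s\rho$ is at most $2\eps+\Tr[X\sigma'X^\dag]\le2\eps+1/n$. Adding a separable operator to restore the trace at most doubles the distance.
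\end{proof}

In view of (\ref{budget}), the lifetime of a qubit is at most $\exp O(\log^3n)/g$. In particular it is not of the form $\exp(L^a)$ with $a>0$.

\subsection{Examples}

Theorem \ref{main} covers all two-dimensional commuting projector models of spins. Among them are string-net models and twisted quantum doubles, with arbitrary boundaries, domain walls and bounded random couplings. It covers the entropically protected memory of \cite{BAP14}, and anyon models coupled to ordered classical spins, as long as all terms commute.

The Ising model at low temperature shows that $\M$ cannot be replaced by the map onto the Gibbs state. There the sign of the magnetization is long-lived, and it is recorded in the result of the measurement. The four-dimensional toric code shows that, in high dimensions, $K$ has to grow with $L$.

\section{Summary and Conclusion}

In two dimensions, for every commuting finite-range interaction and every positive temperature, the slowly changing states of a thermal semigroup are classical. One measuring channel, determined by the Gibbs state, almost fixes all of them. The error is bounded by the entropy production, uniformly in the size. Long-lived classical order is possible, while long-lived phase relations are not. This excludes a self-correcting quantum memory in the whole class, whether its protection is meant to be energetic or entropic.

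Three questions remain open. The first is the case of strongly noncommuting interactions, where we know no decomposition of $\sigma$ into local weights. The second is whether the factor $\exp(c\beta^2J^2)$ can be replaced by an Arrhenius law. The third is whether an encoding with large excess free energy can really reach a lifetime of order $n$.

\section{Appendix}

\subsection*{Decomposing a perturbed Gibbs state}

Expansions with positive terms have been used in \cite{BLMT24} to prove separability at high temperature. Here we expand around $e^{-\beta H^0}$ instead of the unit matrix. The positivity of the coefficients is a case of Dobrushin's criterion, see \cite{SS05}; we include the short argument.

\begin{lem}\label{polymer}{\bf Sums of local weights.}
In the setting of Theorem \ref{perturb}, with $\lambda$ small enough, let $b=\lceil2\log n\rceil$. Then $\sigma=\sum_\Gamma w_\Gamma+\sigma'$, where $0\le\sigma'\le\sigma/n$. The $w_\Gamma$ are local weights of range $6rb$ and size $\exp(Cb^2)$.
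\end{lem}
\begin{proof}
The operator $Y=e^{\beta H^0/2}e^{-\beta H}e^{\beta H^0/2}$ is the ordered exponential of $-\sum_xV_x(s)$ over $|s|\le\beta/2$, where $V_x(s)=e^{sH^0}V_xe^{-sH^0}$. As $H^0$ is commuting, $V_x(s)$ acts within distance $2r$ of $x$, and $\|V_x(s)\|\le\|V_x\|e^{\beta Jm^2}$.

Let $u_B$ be the sum of those terms of the Dyson series in which the set of occurring indices $x$ is exactly $B$. It is selfadjoint, since it is an alternating sum of the operators $Y$ formed with the perturbations in subsets of $B$. Put $\mu=(12r+1)^2$ and $\eps=1/(5e\mu2^\mu)$. For small $\lambda$,
\[
\|u_B\|\le\big(\exp(\lambda e^{\beta Jm^2})-1\big)^{|B|}\le\eps^{|B|}.
\]

Link two sites if their distance is at most $6r$, and call the connected sets \emph{polymers}. At most $(e\mu)^j$ polymers of $j$ sites contain a given site. A \emph{family} $\Gamma$ is a set of polymers with mutual distances greater than $6r$. The operator $u_B$ factorizes over the components of $B$, so $Y=\sum_\Gamma\prod_{\gamma\in\Gamma}u_\gamma$.

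Put $a_\gamma=2\eps^{|\gamma|}$ and insert $u_\gamma=(a_\gamma+u_\gamma)-a_\gamma$. Then
\[
Y=\sum_\Gamma Z(A_\Gamma)\prod_{\gamma\in\Gamma}(a_\gamma+u_\gamma),\qquad
\eps^{|\gamma|}\le a_\gamma+u_\gamma\le3\eps^{|\gamma|}.
\]
Here $A_\Gamma$ is the set of sites at distance greater than $6r$ from $\Gamma$, and $Z(A)$ is the sum of $\prod_\gamma(-a_\gamma)$ over all families inside $A$.

We claim $Z(A)\ge Z(A\setminus x)/2>0$ for $x\in A$, and use induction on $|A|$, starting with $Z(\emptyset)=1$. We have
\[
Z(A)=Z(A\setminus x)-\sum_{x\in\gamma\subset A}a_\gamma\,Z(A\cap A_{\{\gamma\}}).
\]
The set $A\cap A_{\{\gamma\}}$ arises from $A\setminus x$ by removing at most $\mu|\gamma|$ sites. By induction the last sum is at most $Z(A\setminus x)\sum_{j\ge1}2\cdot5^{-j}=Z(A\setminus x)/2$. This proves the claim.

Now define the positive operators
\[
w_\Gamma=\frac{Z(A_\Gamma)}{\Tr e^{-\beta H}}\;e^{-\beta H^0/2}\prod_{\gamma\in\Gamma}(a_\gamma+u_\gamma)\,e^{-\beta H^0/2}.
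\]
Their sum over all families is $\sigma$. By the claim, $w_\Gamma\le3(2^\mu\eps)^{|\gamma|}\,w_{\Gamma\setminus\{\gamma\}}$ for $\gamma\in\Gamma$. Let $\sigma'$ be the sum over the families which contain a polymer of more than $b$ sites. Then
\[
\sigma'\le3n\sum_{j>b}5^{-j}\,\sigma\le\sigma/n .
\]

Consider one of the remaining families. Let $H^0_\gamma$ be the sum of the terms of $H^0$ which touch the $2r$-neighbourhood of $\gamma$. No term touches two of these neighbourhoods. Up to a number, $w_\Gamma$ is thus the product of the operators
\[
e^{-\beta H^0_\gamma/2}(a_\gamma+u_\gamma)e^{-\beta H^0_\gamma/2},\qquad\gamma\in\Gamma,
\]
and of the Boltzmann factors of all other terms of $H^0$. These factors commute, and each acts on a set of diameter at most $6rb$. The factor of $\gamma$ has condition number at most $3e^{c\beta J|\gamma|}$. The factors touching a square of side $24rb$ lie inside a square of area $cb^2$, and the polymers are disjoint. This gives the stated size.
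\end{proof}

\begin{thebibliography}{BLMT24}\small
\bibitem[AFH09]{AFH09} R. Alicki, M. Fannes, M. Horodecki, J. Phys. A {\bf 42} (2009) 065303.
\bibitem[AHHH10]{AHHH10} R. Alicki, M. Horodecki, P. Horodecki, R. Horodecki, Open Syst. Inf. Dyn. {\bf 17} (2010) 1.
\bibitem[B16]{B16} B. J. Brown, D. Loss, J. K. Pachos, C. N. Self, J. R. Wootton, Rev. Mod. Phys. {\bf 88} (2016) 045005.
\bibitem[BAP14]{BAP14} B. J. Brown, A. Al-Shimary, J. K. Pachos, Phys. Rev. Lett. {\bf 112} (2014) 120503.
\bibitem[BC25]{BC25} T. Bergamaschi, C.-F. Chen, arXiv:2510.08533.
\bibitem[BCV25]{BCV25} T. Bergamaschi, C.-F. Chen, U. Vazirani, \emph{A structural theory of quantum metastability}, preprint (2025).
\bibitem[BDL26]{BDL26} S. Balasubramanian, M. Davydova, T.-C. Lin, \emph{A passive self-correcting quantum memory in three dimensions}, preprint (2026).
\bibitem[BLMT24]{BLMT24} A. Bakshi, A. Liu, A. Moitra, E. Tang, \emph{High-temperature Gibbs states are unentangled and efficiently preparable}, FOCS 2024.
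\bibitem[BNT08]{BNT} B. Baumgartner, H. Narnhofer, W. Thirring, \emph{Analysis of quantum semigroups with GKS--Lindblad generators I. Simple generators}, J. Phys. A {\bf 41} (2008) 065201.
\bibitem[BT09]{BT09} S. Bravyi, B. Terhal, New J. Phys. {\bf 11} (2009) 043029.
\bibitem[BV05]{BV05} S. Bravyi, M. Vyalyi, Quantum Inf. Comput. {\bf 5} (2005) 187.
\bibitem[CDL26]{CDL26} H. Chen, Z. Ding, J. Lu, arXiv:2610.31571.
\bibitem[D74]{D74} E. B. Davies, Commun. Math. Phys. {\bf 39} (1974) 91.
\bibitem[DKLP02]{DKLP02} E. Dennis, A. Kitaev, A. Landahl, J. Preskill, J. Math. Phys. {\bf 43} (2002) 4452.
\bibitem[DLL24]{DLL24} Z. Ding, B. Li, L. Lin, arXiv:2404.05998.
\bibitem[ES88]{ES88} R. G. Edwards, A. D. Sokal, Phys. Rev. D {\bf 38} (1988) 2009.
\bibitem[GKS76]{GKS76} V. Gorini, A. Kossakowski, E. C. G. Sudarshan, J. Math. Phys. {\bf 17} (1976) 821.
\bibitem[H11]{H11} M. B. Hastings, Phys. Rev. Lett. {\bf 107} (2011) 210501.
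\bibitem[HS87]{HS87} R. Holley, D. Stroock, J. Stat. Phys. {\bf 46} (1987) 1159.
\bibitem[K86]{K86} H. Kosaki, J. Operator Theory {\bf 16} (1986) 335.
\bibitem[KLT16]{KLT16} A. K\'om\'ar, O. Landon-Cardinal, K. Temme, Phys. Rev. A {\bf 93} (2016) 052337.
\bibitem[KT13]{KT13} M. J. Kastoryano, K. Temme, J. Math. Phys. {\bf 54} (2013) 052202.
\bibitem[L76]{L76} G. Lindblad, Commun. Math. Phys. {\bf 48} (1976) 119.
\bibitem[LP13]{LP13} O. Landon-Cardinal, D. Poulin, Phys. Rev. Lett. {\bf 110} (2013) 090502.
\bibitem[LPP23]{LPP23} A. Lucia, D. P\'erez-Garc\'ia, A. P\'erez-Hern\'andez, Forum Math. Sigma {\bf 11} (2023) e107.
\bibitem[S78]{S78} H. Spohn, J. Math. Phys. {\bf 19} (1978) 1227.
\bibitem[S26]{S26} S. Stengele et al., arXiv:2605.19640.
\bibitem[SS05]{SS05} A. D. Scott, A. D. Sokal, J. Stat. Phys. {\bf 118} (2005) 1151.
\bibitem[W26]{W26} L. Wang, arXiv:2611.21411.
\end{thebibliography}

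\end{document}
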